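\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\theoremstyle{definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{atom}[theorem]{}
\numberwithin{equation}{theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bD}{\mathbb{D}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
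\newcommand{\tX}{\widetilde{X}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\md}{\mathrm{mod}}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QC}{QC}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\pr}{pr}

\title{Coherent Springer sheaves are Cohen--Macaulay in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Zhu's conjecture that the tame and unipotent coherent Springer sheaves are maximal Cohen--Macaulay sheaves in cohomological degree $0$, over $\Z[1/p]$ and for every tamely ramified quasi-split group. The same holds for the spectral Eisenstein series of the structure sheaf, for any parabolic and with no restriction on ramification. More generally, we extend Propp's t-exactness theorem for the universal trace functor from characteristic $0$ to every characteristic other than $p$, and from unipotent parameters of split groups to all tame parameters. The main step is an elementary construction of a tilting bundle on the twisted multiplicative Grothendieck resolution in arbitrary characteristic.
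\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Origins of the problem}

\begin{atom}
Let $\check G$ be a quasi-split connected reductive group over a nonarchimedean local field $F$, whose residue field $\mathbb{F}_q$ has characteristic $p$. Let $G$ be the dual group over $\Z[1/p]$, and let $\Par_G$ be its stack of Langlands parameters \cite{DHKM,FS,Zhu1}. A standard parabolic $P\subset G$ stable under the Weil group gives a proper map $\Par_P\to\Par_G$. The \emph{coherent Springer sheaves} are the pushforwards of structure sheaves along this map and its unipotent variants. In the categorical local Langlands correspondence they play the role of representations compactly induced from an Iwahori subgroup or its pro-$p$ radical.

The stack $\Par_P$ is derived in general, and the map has fibers of positive dimension. These pushforwards could therefore have cohomology on both sides of degree $0$. Zhu conjectured that they do not, with integral coefficients and for all tamely ramified groups \cite[Conj.~4.4.2]{Zhu1}. He observed that they would then be maximal Cohen--Macaulay. Conjectures in characteristic $0$ appear in \cite[Conj.~4.15]{BCHN} and \cite[Conj.~2.17]{Hel}.
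\end{atom}

\begin{atom}
The closest earlier result is due to Propp \cite[Thm.~1.2.2, Cor.~1.2.4]{Pro}. For split groups and coefficients of characteristic $0$, he bounded the universal trace functor of a partial affine Hecke category in terms of an exotic t-structure. He deduced that the unipotent coherent Springer sheaves lie in degree $0$. A Lie algebra analogue at $q=1$ goes back to Ginzburg \cite{Gin}. Further results in characteristic $0$ on generalized coherent Springer sheaves are in \cite{BMK,HSX,Zhu2}.

In characteristic $\ell>0$, Sempliner--Yang \cite{SY} generalized \cite[Thm.~5.10]{Zhu2}. For split groups, they show that Zhu's functor takes unipotent representations of $\check G(\mathbb{F}_q)$ to maximal Cohen--Macaulay sheaves. Their theorem restricts $\ell$ and assumes statements in tame local geometric Langlands. A weaker form is unconditional for $\ell$ larger than the Coxeter number, with two exceptions.

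The arguments of \cite{Pro} and \cite{SY} rest on the noncommutative Springer resolution of \cite{BM} and on the coherent realization of the affine Hecke category, respectively. These are not available at small primes. We give an argument that uses neither, and prove Zhu's conjecture in full.
\end{atom}

\subsection{Statement of results}

\begin{atom}\label{atm:cases}
Suppose first that $\check G$ splits over a tame extension. A choice of generators of the tame Weil group gives an action of
\[
\Gamma_q:=\langle\tau,\sigma\mid\sigma\tau\sigma^{-1}=\tau^q\rangle
\]
on $G$ preserving a Borel pair $T\subset B$. The formula $\phi(g):=\sigma^{-1}g^q\sigma$ defines a self-map of the coset $G\tau\subset G\rtimes\Gamma_q$. The stack of tame parameters is its derived fixed locus $\cL_\phi(G\tau/G)=Z/G$, where
\[
Z:=\{(g,h)\in G\tau\times G: h\phi(g)h^{-1}=g\}.
\]
Let $P\supset B$ be a $\Gamma_q$-stable parabolic. Write $U_P$ and $U$ for the unipotent radicals of $P$ and $B$. We consider normal subgroups $N\subset P$ of three kinds:
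\begin{enumerate}[label=(\Roman*)]
\item $N=P$;
\item $\tau$ acts trivially on $G$, and $N=U_P$;
\item $P=B$, and $N=U\cdot(1-\tau)T$.
\end{enumerate}
Set $\tX_N:=G\times^PN\tau$ and $X_N:=\tX_N/G=N\tau/P$. For a character $\lambda$ of $P$, let $\cS_N(\lambda)$ be the pushforward of $\O(\lambda)$ along $\cL_\phi X_N\to Z/G$.

Thus $\cS_B(0)$ is Zhu's tame coherent Springer sheaf. Case (III) gives its unipotent variant, and case (II) gives the partial coherent $q$-Springer sheaves of \cite{Pro}. Fix an algebraically closed coefficient field $k$ of any characteristic other than $p$.
\end{atom}

\begin{theorem}\label{thm:A}
The category $\QC(\tX_N)$ has a $G$-equivariant compact generator $\cE_N$ whose derived endomorphism algebra is connective. If $P=B$, then $\cE_N$ is a tilting vector bundle.
\end{theorem}

\begin{atom}\label{atm:trace}
Let $\St_N:=\tX_N\times_{G\tau}\tX_N$ be the derived Steinberg variety, and set $d_N:=\dim\tX_N$. The affine Hecke category is $\Coh(\St_N/G)$, and its \emph{universal trace functor} is
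\[
[\cF]:=\pi_*\delta^*\cF\in\Coh(Z/G),\qquad \St_N\xleftarrow{\ \delta\ }Z\times_{G\tau}\tX_N\xrightarrow{\ \pi\ }Z,\qquad \delta(h,y):=(y,h\phi(y)).
\]
As in \cite{Pro}, the \emph{exotic} degrees of $\cF$ are the cohomological degrees of the bimodule
\[
\cF_\md:=\Hom_{\St_N}(\cE_N^\vee\boxtimes\cE_N,\cF).
\]
The monoidal dual of $\cF$ is $\cF^\vee:=\sw^*\bD(\cF)[-d_N]$, where $\sw$ exchanges the two factors and $\bD$ is Grothendieck--Serre duality on $\St_N$. We take these formulas as definitions; see \cite[\S C.3]{Pro} for their categorical meaning. Our main result is the following.
\end{atom}

\begin{theorem}\label{thm:B}
Let $\cF\in\Coh(\St_N/G)$.
\begin{enumerate}
\item If $\cF_\md$ lies in degrees $[a,b]$, then $[\cF]$ lies in degrees $[a-d_N,b]$. In particular, the trace is right t-exact.
\item If $(\cF^\vee)_\md$ is connective, then $[\cF]$ is coconnective.
\item If $\cF_\md$ and $(\cF^\vee)_\md$ are both connective, then $[\cF]$ is a maximal Cohen--Macaulay sheaf in degree $0$.
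\end{enumerate}
\end{theorem}

\begin{atom}
For the applications we return to $\Z[1/p]$ and also allow wild ramification. For any quasi-split $\check G$, let $\Eis_P(\lambda)$ be the pushforward of $\O(\lambda)$ along $\Par_P\to\Par_G$. Write $\bar\lambda\in X^*(T)_\R$ for the average of $\lambda$ under the Weil group.
\end{atom}

\begin{theorem}\label{thm:C}
Work over $\Z[1/p]$. Let $\cS$ be either $\cS_N(\lambda)$, for $\check G$ tamely ramified, or $\Eis_P(\lambda)$, for $\check G$ arbitrary.
\begin{enumerate}
\item If $\bar\lambda$ is dominant, then $\cS$ is connective. If $\bar\lambda$ is antidominant, then $\cS$ is coconnective.
\item If $\bar\lambda$ is orthogonal to all coroots, for instance if $\lambda=0$, then $\cS$ is a coherent sheaf in degree $0$. It is flat over $\Z[1/p]$, with maximal Cohen--Macaulay fibers.
\end{enumerate}
\end{theorem}

\begin{atom}
By flatness, (2) persists over every $\Z[1/p]$-algebra. Taking $P=B$ and $\lambda=0$ gives Zhu's conjecture. The proof applies equally to the $C$-groups that he uses (see \S\ref{atm:general}).

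We do not treat the mixed category of \cite{Pro}, in which $q$ is a free parameter in $\mathbb{G}_m$. Nor do we address Hansen's conjecture \cite[Conj.~3.2.1]{Han}, which concerns arbitrary levels and all strata of $\mathrm{Bun}_{\check G}$.
\end{atom}

\subsection{Strategy of the proof}

\begin{atom}
The line bundles on $X:=B\tau/B$ form an exceptional collection over a Laurent polynomial ring. Given a point $x$ of the real weight space, we mutate this collection so that it is ordered by distance from $x$. The resulting objects generate a subcategory $\cD_x$ of ``connective'' complexes. The crux is that $\cD_x$ is stable under tensoring with any $G$-module that has a good filtration.

Two facts give this. First, the functors attached to finite simple reflections carry the collection centered at $x$ to the collection centered at the reflected point. Second, $\cD_x$ shrinks as $x$ moves in a dominant direction. The second fact comes down to right t-exactness of restriction to $T\tau/T$. Together they reduce the claim to a vanishing theorem for dominant line bundles, which is known in all characteristics. No braid relations are used, nor any functor attached to an affine simple reflection. This is what makes the argument uniform in the twisted types.

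Several ideas come from earlier work. Ordering weights by length is van der Kallen's device for $B$-modules \cite{vdK}. Mutated collections of line bundles define the exotic t-structure in \cite{Bez}, and their tilting objects are studied in positive characteristic in \cite{MR}. The reflection functors are modeled on \cite{BR}. The monotonicity of $\cD_x$ is a form of the braid positivity of \cite{BM}. Our weight filtration is of the kind used in \cite{HL}. The passage from a generator to connectivity of traces is Propp's, the passage to coconnectivity by duality is Zhu's, and the reduction of wild parameters to tame ones follows \cite{DHKM}.
\end{atom}

\subsection{Overview}

Section~\ref{sec:weights} constructs the mutated collections, and Section~\ref{sec:wall} studies their dependence on $x$. Section~\ref{sec:ncr} proves Theorem~\ref{thm:A} and compares $\cE_N$ with its pullback along $\phi$. Theorems~\ref{thm:B} and~\ref{thm:C} are proved in Section~\ref{sec:trace}.

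\subsection{Assumptions and notation}

\begin{atom}
All functors, $\Hom$-spaces and fiber products are derived. A complex is \emph{connective} if it lies in degrees $\le0$, and \emph{coconnective} if it lies in degrees $\ge0$. The \emph{aisle generated} by a set of objects is its closure under extensions, summands and the shift $[1]$. The roots of $B$ are negative. We work over $k$ until the final paragraph, and abbreviate $X:=X_B$ and $\tX:=\tX_B$.
\end{atom}

\begin{atom}\label{atm:general}
We allow any action of $\Gamma_q$ on a connected reductive group $G$ with finite image in $\operatorname{Out}(G)$. In this generality, we replace $\tau$ and $\sigma$ by elements of $G\tau$ and $G\sigma$ normalizing $T\subset B$. This does not change $Z/G$. We then have $\sigma\tau\sigma^{-1}\in T\tau^q$, so $\phi$ preserves $T\tau$, $B\tau$ and $P\tau$. In cases (II) and (III), we assume that no replacement is needed.

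The lower bounds in our theorems use one more hypothesis:
\begin{equation}\label{eqn:dim}
Z\text{ is a classical scheme, hence a local complete intersection of dimension }\dim G.
\end{equation}
For $L$-groups and $C$-groups this is known, as is its analogue for the whole of $\Par_G$ \cite{DHKM,FS,Zhu1}.
\end{atom}

\section{Weights on the Grothendieck resolution}\label{sec:weights}

\subsection{The weight filtration}

\begin{atom}
Set $\Lambda:=X^*(T)/(1-\tau)X^*(T)$, and identify $\Lambda_\R$ with $X^*(T)_\R^\tau$. Fix an inner product invariant under $W$, $\tau$ and $\sigma$. The simple roots in a $\tau$-orbit have a common image $\alpha\in\Lambda$. Let $\Sigma$ be the set of these images, and let $s_\alpha$ be the longest element of the parabolic subgroup of $W$ attached to the orbit.

By \cite[\S1]{Ste}, the $s_\alpha$ are Coxeter generators of $W^\tau$ and act on $\Lambda_\R$ as the reflections in the vectors $\alpha$. Since $s_\alpha\lambda-\lambda\in\Z\alpha$ for $\lambda\in\Lambda$, we have $s_\alpha\lambda=\lambda-\pair{\lambda}{\alpha}\alpha$ with $\pair{\lambda}{\alpha}\in\Z$. Hence $\Phi:=W^\tau\Sigma$ is a reduced root system with base $\Sigma$.

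The \emph{walls} are the hyperplanes $\pair{x}{\beta}=n$, for $\beta\in\Phi$ and $n\in\Z$. A point on no wall is \emph{regular}, and the connected components of the regular set are the \emph{alcoves}. We write $\lambda\preceq\mu$ if $\mu-\lambda\in\N\Sigma$. The half sum $\rho\in\Lambda_\R$ of the positive roots of $G$ is strictly dominant and $\sigma$-invariant.
\end{atom}

\begin{atom}
Let $A:=k[T\tau]^T$, a Laurent polynomial ring. The algebra $k[T\tau]$ contains a unit of each $T$-weight in $(1-\tau)X^*(T)$. So the weight spaces of a $T$-equivariant $k[T\tau]$-module are $A$-modules indexed by $\Lambda$, and $X$ carries a line bundle $\O(\lambda)$ for each $\lambda\in\Lambda$. We have $k[B\tau]=k[U]\otimes k[T\tau]$, and the augmentation ideal of $k[U]$ has weights $\succ0$ with finite multiplicities.

Let $\iota\colon T\tau/T\to X$ be the natural map. For a bounded quasi-coherent complex $\cF$ on $X$, let $\cF_\nu$ be the $\nu$-weight space of $\RG(B\tau,\cF)$, and let $\wt_\nu\cF$ be that of $\RG(T\tau,\iota^*\cF)$. The \emph{weights} of $\cF$ are the $\nu$ with $\wt_\nu\cF\ne0$. Put $\cC:=\Perf(X)$.
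\end{atom}

\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item If $\cF_{\nu'}=0$ for all $\nu'\prec\nu$, then $\Hom(\O(\nu),\cF)\to\cF_\nu\to\wt_\nu\cF$ are isomorphisms.
\item The complex $\Hom(\O(\nu),\O(\lambda))$ is perfect over $A$. It vanishes unless $\nu\succeq\lambda$, and equals $A$ if $\nu=\lambda$.
\item Every $\cF\in\cC$ is a finite iterated extension of the objects $\O(\nu)\otimes_A\wt_\nu\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
The normalized cochain complex of $U$ computes $\Hom(\O(\nu),\cF)$. The Koszul complex of $T\tau\subset B\tau$ computes $\wt_\nu\cF$. In each, the zeroth term is $\cF_\nu$, and the other terms are sums of complexes $\cF_{\nu'}$ with $\nu'\prec\nu$. This gives (1). For $\cF=\O(\lambda)$, the first complex is a bounded complex of finite free $A$-modules, and we get (2).

For (3), let $\cF\ne0$. The set $\{\nu:\cF_\nu\ne0\}$ lies in finitely many translates of $\N\Sigma$. So each of its elements dominates a minimal one, and by (1) the minimal ones are weights. Hence $\cF$ has a weight, and any minimal weight $\nu$ satisfies the hypothesis of (1). The evaluation map $\O(\nu)\otimes_A\Hom(\O(\nu),\cF)\to\cF$ is then an isomorphism on $\wt_\nu$. Its cone has one weight fewer, and we conclude by induction.
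\end{proof}

\subsection{Costandard objects}

\begin{atom}
For $x\in\Lambda_\R$, let $\cC^x_{<r}$ (resp.\ $\cC^x_{\le r}$) consist of the objects of $\cC$ whose weights satisfy $|\nu-x|<r$ (resp.\ $\le r$). It is the thick subcategory generated by the corresponding line bundles.

List the weights in the open ball as $\nu_1,\nu_2,\dots$, so that $\nu_i\prec\nu_j$ implies $i<j$. Given $\cF_0\in\cC$, let $\cF_j$ be the cone of $\O(\nu_j)\otimes_A\Hom(\O(\nu_j),\cF_{j-1})\to\cF_{j-1}$. By Lemma~\ref{lem:weights}(2), the last object is right orthogonal to $\cC^x_{<r}$. This constructs the left adjoint $\pr^x_r$ to the inclusion of $(\cC^x_{<r})^\perp$. Define
\[
\nabla^x_\lambda:=\pr^x_{|\lambda-x|}\O(\lambda),\qquad\Delta^x_\lambda:=(\nabla^{-x}_{-\lambda})^\vee.
\]
\end{atom}

\begin{lemma}\label{lem:nabla}
\begin{enumerate}
\item We have $\wt_\lambda\nabla^x_\lambda=A$. The other weights of $\nabla^x_\lambda$ lie in $\{\nu\succ\lambda:|\nu-x|<|\lambda-x|\}$, and $\nabla^x_\lambda$ depends only on this set and on $\lambda$.
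\item If $\lambda-x$ is dominant, then every $\nu\succ\lambda$ is farther from $x$ than $\lambda$, and $\nabla^x_\lambda=\O(\lambda)$. Dually, if $\lambda-x$ is antidominant, then every $\nu\prec\lambda$ is farther from $x$ than $\lambda$, and $\Delta^x_\lambda=\O(\lambda)$.
\item For small $\epsilon>0$, depending on $\lambda$, we have $\nabla^{x-\epsilon\rho}_\lambda\simeq\nabla^x_\lambda$.
\item Any $\cF\in\cC^x_{\le r}\cap(\cC^x_{<r})^\perp$ is an iterated extension of the objects $\nabla^x_\nu\otimes_A\wt_\nu\cF$ with $|\nu-x|=r$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $\cF_0=\O(\lambda)$, the steps with $\nu_j\not\succ\lambda$ change nothing. This proves (1). Expanding $|\lambda-x+\gamma|^2$ for $\gamma\in\N\Sigma$ gives (2). If $\nu\succ\lambda$ and $|\nu-x|=|\lambda-x|$, then $\nu$ is farther than $\lambda$ from $x-\epsilon\rho$. So the set in (1) is the same for $x$ and $x-\epsilon\rho$, which proves (3). For (4), apply $\pr^x_r$ to the filtration of Lemma~\ref{lem:weights}(3).
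\end{proof}

\subsection{A vanishing theorem}

\begin{atom}\label{atm:vdk}
Suppose for the moment that $G$ is semisimple and simply connected. Let $\mathsf P(\mu)$ and $\mathsf Q(\mu)$ be the dual Joseph modules and minimal relative Schubert modules of $B$. We use the following results, valid in all characteristics; see also \cite[\S3]{SvdK}.
\begin{enumerate}[label=(\alph*)]
\item The $B\times B$-module $k[B]$ has an exhaustive increasing filtration with quotients $\mathsf P(-\mu)\boxtimes\mathsf Q(\mu)$ \cite[Thm.~1.13]{vdK}.
\item $H^i(B,\mathsf P(\mu)\otimes\mathsf Q(\nu))=0$ for $i>0$ \cite[Thm.~2.20]{vdK}.
\item Modules filtered by the $\mathsf P(\mu)$ are stable under tensoring with dominant characters, and with $G$-modules that have a good filtration \cite[\S5]{Mat}.
\end{enumerate}
We call a finite-dimensional $G$-module \emph{good} if it has a good filtration.
\end{atom}

\begin{proposition}\label{prop:vanish}
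If $\lambda\in\Lambda$ is dominant and $V$ is good, then $\RG(X,V\otimes\O(\lambda))$ is connective.
\end{proposition}

\begin{proof}
Let $G'\to G$ be the central isogeny from the product of the simply connected cover of $[G,G]$ with the radical of $G$. The automorphism $\tau$ lifts to $G'$. The kernel is diagonalizable, so $k[B\tau]$ is a summand of the $B'$-module $k[B'\tau]$, and $B$ and $B'$ have the same cohomology on $B$-modules. We may thus assume $G=G'$. The central torus does not affect (a)--(c).

Now $\tau$ permutes the fundamental weights, so $\lambda$ has a dominant lift to $X^*(T)$. The $B$-module $k[B\tau]$ is the restriction of $k[B]$ along $b\mapsto(b,\tau(b))$, and twisting by $\tau$ permutes the modules $\mathsf Q(\mu)$. The claim follows from (a)--(c).
\end{proof}

\section{Wall-crossing}\label{sec:wall}

\subsection{Reflection functors}

\begin{atom}
Let $P\supset B$ be a $\tau$-stable parabolic with Levi factor $M$. Let $\Sigma_P\subset\Sigma$ and $W_P\subset W^\tau$ be the corresponding subset and subgroup. The map $\varpi\colon X\to P\tau/P$ is representable and proper, so $\Xi_P:=\varpi^*\varpi_*$ is an endofunctor of $\cC$. When $\Sigma_P=\{\alpha\}$, let $S_\alpha$ be the fiber of the counit $\Xi_P\to\mathrm{id}$.
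\end{atom}

\begin{lemma}\label{lem:Xi}
Let $\lambda\in\Lambda$, and let $z\in\Lambda_\R$ be fixed by $W_P$.
\begin{enumerate}
\item The weights of $\Xi_P\O(\lambda)$ lie in $\lambda+\Z\Sigma_P$. For $\nu\in W_P\lambda$, the complex $\wt_\nu\Xi_P\O(\lambda)$ is a free $A$-module in degree $0$, of rank $|\mathrm{Stab}_{W_P}(\lambda)|$. All other weights are closer to $z$ than $\lambda$ is.
\item The complex $\wt_\lambda S_\alpha\O(\lambda)$ vanishes if $\pair{\lambda}{\alpha}>0$, and is isomorphic to $A$ if $\pair{\lambda}{\alpha}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By base change, $\iota^*\Xi_P\O(\lambda)$ is $\RG(Y,\O(\lambda))$, where $Y\subset T\tau\times P/B$ is the derived scheme of fixed points. We filter it by local cohomology along the Bruhat cells of $P/B$. An element of $T\tau$ carries the cell of $w$ to that of $\tau(w)$, so only $w\in W_P$ contribute.

Fix such a $w$. Let $U_w$ be the $w$-conjugate of the positive maximal unipotent subgroup of $M$. Its orbit through $wB$ is an open chart, $T$-equivariantly isomorphic to $\fu:=\operatorname{Lie}U_w$. On this chart $\O(\lambda)$ is trivial of weight $w\lambda$. Write $\fu=\fu^+\oplus\fu^-$ according to the sign of the roots. The Bruhat cell is the coordinate subspace $\fu^-$.

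In the chart, $Y$ is the derived fiber over $1$ of the $T$-equivariant map
\[
T\tau\times U_w\to U_w,\qquad (g,u)\mapsto u^{-1}gug^{-1}.
\]
So $\O_Y$ is a Koszul complex with terms $\bigwedge^\bullet\fu^*$. The local cohomology of $k[\fu]$ along $\fu^-$ is $\Sym(\fu^-)^*\otimes\Sym\fu^+\otimes\det\fu^+$, in degree $\dim\fu^+$. Hence the contribution of $w$ has a finite filtration with quotients
\[
k[T\tau](w\lambda)\otimes\Sym(\fu^-)^*\otimes\Sym\fu^+\otimes{\textstyle\bigwedge^i}(\fu^-)^*\otimes{\textstyle\bigwedge^j}\fu^+\,[i-j].
\]
Its weights lie in $w\lambda+\N\Sigma_P$, and its part of weight $w\lambda$ is $A$, in degree $0$.

Let $\lambda_-\in W_P\lambda$ be antidominant for $\Sigma_P$. We conclude that all weights lie in $\lambda_-+\N\Sigma_P$, and that $\wt_{\lambda_-}$ is free of the stated rank. Lifts of elements of $W_P$ to $M$ normalize $T\tau$ and act on $Y$. They permute the weight spaces, semilinearly over $A$. So the antidominant conjugate of any weight has the form $\nu_-=\lambda_-+\gamma$ with $\gamma\in\N\Sigma_P$. Then
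\[
|\lambda_--z|^2-|\nu_--z|^2=-2(\gamma,\nu_-)+|\gamma|^2,
\]
which is positive unless $\gamma=0$. This proves (1).

For (2), put $s:=s_\alpha$. The counit is restriction to the section of $Y\to T\tau$ through the base point of $P/B$. Conjugating by a lift of $s$, we may instead study restriction to the section through $sB$, in weight $s\lambda$. This restriction factors through the contribution of the open cell, and in weight $s\lambda$ it is an isomorphism on that contribution. Its fiber in weight $s\lambda$ therefore comes from the closed cell alone. The latter has weights in $\lambda+\N\alpha$, with $A$ in weight $\lambda$, and (2) follows.
\end{proof}

\begin{atom}
For a finite-dimensional $G$-module $V$, set
\[
H_V(x,\lambda;y,\mu):=\Hom_X(\Delta^x_\lambda,V\otimes\nabla^y_\mu).
\]
Tensoring with line bundles shows that this complex is unchanged when all four arguments are translated by an element of $\Lambda$.
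\end{atom}

\begin{proposition}\label{prop:move}
Let $\alpha\in\Sigma$ and $s:=s_\alpha$. Suppose that $\pair{x}{\alpha}$ and $\pair{y}{\alpha}$ both lie in $(0,1)$, or both lie in $(-1,0)$. Then $H_V(x,\lambda;y,\mu)\simeq H_V(sx,s\lambda;sy,s\mu)$ as complexes of vector spaces.
\end{proposition}

\begin{proof}
By symmetry we may assume that both lie in $(0,1)$. Write $S:=S_\alpha$, $\xi:=\pair{x}{\alpha}$ and $n:=\pair{\lambda}{\alpha}$. By Lemma~\ref{lem:Xi}, we have $\wt_{s\lambda}S\O(\lambda)\simeq A$. Any other weight $\nu$ of $S\O(\lambda)$ lies in $\lambda+\Z\alpha$, and $m:=\pair{\nu}{\alpha}$ satisfies
\[
-n<m\le n-2\quad\text{if }n>0,\qquad\qquad n\le m<-n\quad\text{if }n\le0.
\]
In both cases $|m+\xi|<|n-\xi|$, which means that $|\nu-sx|<|\lambda-x|$. In particular, $S$ carries $\cC^x_{<r}$ into $\cC^{sx}_{<r}$.

By the projection formula, $\RG(X,\cF\otimes S\cG)$ is the fiber of the product map
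\[
\RG(P\tau/P,\varpi_*\cF\otimes\varpi_*\cG)\to\RG(X,\cF\otimes\cG).
\]
This is symmetric in $\cF$ and $\cG$. Hence $S^\dagger\cF:=(S(\cF^\vee))^\vee$ defines a left adjoint of $S$. The previous paragraph applies at the point $-sx$, and shows that $S^\dagger$ carries $\cC^{sx}_{<r}$ into $\cC^x_{<r}$.

Take $r=|\lambda-x|$. It follows that $S\nabla^x_\lambda$ is right orthogonal to $\cC^{sx}_{<r}$. It agrees with $S\O(\lambda)$ modulo this subcategory, so Lemma~\ref{lem:nabla}(4) gives $S\nabla^x_\lambda\simeq\nabla^{sx}_{s\lambda}$. The same holds at $y$. Applying it at $-sx$ and dualizing gives $S^\dagger\Delta^{sx}_{s\lambda}\simeq\Delta^x_\lambda$. Since $S$ commutes with $V\otimes-$, the result follows by adjunction.
\end{proof}

\begin{atom}
Suppose that $x$ and $y$ are regular, and that no wall orthogonal to $\alpha\in\Sigma$ separates them. After translating by a multiple of $\alpha$, Proposition~\ref{prop:move} applies. So $H_V(x,\lambda;y,\mu)$ is invariant under an affine map with linear part $s_\alpha$ that preserves $\Lambda$ and the set of walls. We call this a \emph{move}. When $x$ and $y$ share an alcove, all moves are available. We can then make $\lambda-x$ antidominant or, if we prefer, make $\mu-y$ dominant.
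\end{atom}

\subsection{Aisles attached to alcoves}

\begin{atom}
For any $x\in\Lambda_\R$, let $\cD_x\subset\cC$ be the aisle generated by the objects $\nabla^x_\lambda$, for $\lambda\in\Lambda$. It contains $\nabla^x_\lambda\otimes_AE$ for every connective perfect $A$-complex $E$.
\end{atom}

\begin{lemma}\label{lem:aisle}
Let $x$ be regular.
\begin{enumerate}
\item $\Hom(\Delta^x_\lambda,\nabla^x_\mu)$ is $A$ if $\lambda=\mu$, and $0$ otherwise.
\item Every $\cF\in\cC$ is a finite iterated extension of the objects $\nabla^x_\lambda\otimes_A\Hom(\Delta^x_\lambda,\cF)$. Thus $\cF\in\cD_x$ if and only if every $\Hom(\Delta^x_\lambda,\cF)$ is connective.
\item Up to isomorphism, $\nabla^x_\lambda$ depends only on $\lambda$ and the alcove of $x$. For any $z\in\Lambda_\R$, we have $\cD_z=\cD_{z-\epsilon\rho}$ for small $\epsilon>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Hom(\Delta^x_\lambda,\nabla^x_\lambda)=\Hom(\O(\lambda),\nabla^x_\lambda)=A$, since $\lambda$ is the smallest weight of $\nabla^x_\lambda$. Now let $\lambda\ne\mu$, and let $y$ lie in the alcove of $x$. We claim that $H_k(x,\lambda;y,\mu)=0$.

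After a sequence of moves, $\lambda-x$ is antidominant, and hence so is $\lambda-y$. Then $\Delta^x_\lambda=\O(\lambda)$. If $|\lambda-y|<|\mu-y|$, the claim holds by definition of $\nabla^y_\mu$. Otherwise, Lemma~\ref{lem:nabla}(1),(2) shows that $\nabla^y_\mu$ has no weight $\preceq\lambda$, and we apply Lemma~\ref{lem:weights}. This proves the claim, and with it (1).

Let $\cF\in\cC^x_{\le r}$. The fiber of $\cF\to\pr^x_r\cF$ lies in $\cC^x_{<r}$, and Lemma~\ref{lem:nabla}(4) describes the target. By induction on the radius, $\cF$ is a finite iterated extension of objects $\nabla^x_\lambda\otimes_AE_\lambda$, one for each $\lambda$. By (1), $E_\lambda\simeq\Hom(\Delta^x_\lambda,\cF)$. This proves (2).

By the claim and (2), we have $\nabla^y_\mu\simeq\nabla^x_\mu\otimes_AE$ for some $E$. Applying $\wt_\mu$ gives $E\simeq A$. The last assertion now follows from Lemma~\ref{lem:nabla}(3).
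\end{proof}

\begin{proposition}\label{prop:mono}
If $y-x$ is dominant, then $\cD_y\subset\cD_x$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:aisle}(3), we may assume that $x$ and $y$ are regular and that $y-x$ is strictly dominant. Perturbing the segment between them, we reduce to the following situation. The points $x$ and $y$ lie in adjacent alcoves, separated by a wall orthogonal to a positive root $\beta$, and $y$ is on the positive side.

We must show that $H_k(x,\lambda;y,\mu)$ is connective for all $\lambda$ and $\mu$. If $\beta$ is not simple, choose $\alpha\in\Sigma$ such that $s_\alpha\beta$ is positive and of smaller height. The move with linear part $s_\alpha$ is available, and it replaces $\beta$ by $s_\alpha\beta$. So we may assume that $\beta=\alpha$ is simple.

Choose $z$ in the interior of the common face of the two alcoves, outside the countably many bisectors of pairs of weights whose difference is not parallel to $\alpha$. Then $\cD_x=\cD_z$. Fix $\mu$, put $r:=|\mu-z|$, and take $y=z+\epsilon\rho$ with $\epsilon$ small. Then $\nabla^y_\mu$ lies in $\cC^z_{\le r}\cap(\cC^z_{<r})^\perp$. By Lemma~\ref{lem:nabla}(4), it suffices to show that $\wt_\lambda\nabla^y_\mu$ is connective for each weight $\lambda\ne\mu$ of $\nabla^y_\mu$ with $|\lambda-z|=r$.

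Such a $\lambda$ satisfies $\lambda\succ\mu$. By the choice of $z$, we get $\lambda=\mu+j\alpha$ with $j>0$. As $\lambda$ is closer to $y$ than $\mu$ is, so is $\mu+i\alpha$ for $0<i\le j$. Because $\alpha$ is simple, these are \emph{all} the elements $\nu$ with $\mu\prec\nu\preceq\lambda$.

Consider $\cI:=\iota_*\O(\mu)$. The map $\iota$ is affine, with base change $B\times^TT\tau\to B\tau$. So $\cI$ is a sheaf in degree $0$, and $\cI_\nu=0$ unless $\nu\succeq\mu$. By adjunction, $\Hom(\cF,\cI)=\Hom_A(\wt_\mu\cF,A)$ for $\cF\in\cC$. This gives a map $\nabla^y_\mu\to\cI$, whose cone we call $\cG$.

The map is an isomorphism on $\Hom(\O(\mu),-)$. For $\mu\prec\nu\preceq\lambda$, the functor $\Hom(\O(\nu),-)$ kills both its source and its target. Also $\cG_\nu=0$ unless $\nu\succeq\mu$. Induction on $\nu$ using Lemma~\ref{lem:weights}(1) now gives $\cG_\nu=\wt_\nu\cG=0$ for all $\nu\preceq\lambda$. Hence $\wt_\lambda\nabla^y_\mu\simeq\wt_\lambda\cI$. The latter is connective, because $\iota^*$ is right t-exact.
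\end{proof}

\begin{theorem}\label{thm:tensor}
If $V$ is good, then $V\otimes\cD_x\subset\cD_x$.
\end{theorem}

\begin{proof}
We may assume that $x$ is regular. We must show that $H_V(x,\lambda;x,\mu)$ is connective. After moves and a translation, we have $\mu=0$ and $x$ is antidominant. Then $\nabla^x_\mu=\O$, so it suffices to show that $V\otimes\O\in\cD_x$.

Put $y:=\epsilon x$ with $\epsilon>0$ small. By Proposition~\ref{prop:mono}, it suffices to show that $V\otimes\O\in\cD_y$. We have $\nabla^{wy}_0=\O$ for all $w\in W^\tau$. Given $\nu\in\Lambda$, choose $w$ with $w(\nu-y)$ antidominant. Then $w\nu$ is antidominant as well. Repeated use of Proposition~\ref{prop:move} gives
\[
\Hom(\Delta^y_\nu,V\otimes\O)\simeq H_V(wy,w\nu;wy,0)=\RG(X,V\otimes\O(-w\nu)).
\]
This is connective by Proposition~\ref{prop:vanish}.
\end{proof}

\begin{corollary}\label{cor:pairing}
Let $x$ be regular, $\cF\in\cD_{-x}$ and $\cG\in\cD_x$. Then $\RG(\tX,\cF\otimes\cG)$ is connective.
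\end{corollary}

\begin{proof}
We may take $\cF=\nabla^{-x}_{-\lambda}=(\Delta^x_\lambda)^\vee$. We have $\RG(\tX,-)=\RG(X,k[G]\otimes-)$, and $k[G]$ is an increasing union of good modules \cite[II.4.20]{Jan}. Now apply Theorem~\ref{thm:tensor}.
\end{proof}

\section{The noncommutative resolution}\label{sec:ncr}

\subsection{The tilting bundle}

\begin{proposition}\label{prop:tilting}
Let $x$ be regular. There is a $G$-equivariant vector bundle $\cE$ on $\tX$ that generates $\QC(\tX)$ and satisfies $\cE\in\cD_x$ and $\cE^\vee\in\cD_{-x}$. It is a tilting bundle.
\end{proposition}

\begin{proof}
We adapt Ringel's construction \cite{Rin}, omitting the superscript $x$. By Lemma~\ref{lem:aisle}(2), we have $\cF^\vee\in\cD_{-x}$ if and only if every $\Hom(\cF,\nabla_\nu)$ is connective. If $|\nu-x|\ge|\mu-x|$, then
\begin{equation}\label{eqn:DD}
\Hom(\Delta_\nu,\Delta_\mu)=\Hom(\Delta_\nu,\nabla_\mu),
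\end{equation}
because the cone of $\Delta_\mu\to\nabla_\mu$ lies in $\cC_{<|\mu-x|}$.

Fix $\lambda$. List the weights closer to $x$ than $\lambda$ as $\mu_1,\mu_2,\dots$, in order of non-increasing distance. Put $\cF_0:=\Delta_\lambda$. Represent $\Hom(\Delta_{\mu_j},\cF_{j-1})$ by a bounded complex $E$ of finite projective $A$-modules, and let $E^{\ge1}\subset E$ be the subcomplex of terms in positive degrees. Let $\cF_j$ be the cone of $\Delta_{\mu_j}\otimes_AE^{\ge1}\to\cF_{j-1}$.

By \eqref{eqn:DD}, this step makes $\Hom(\Delta_{\mu_j},-)$ connective. It does not change $\Hom(\Delta_\nu,-)$ for any other $\nu$ at least as far from $x$. It also preserves connectivity of each $\Hom(-,\nabla_\nu)$, since the $A$-dual of $E^{\ge1}[1]$ is connective. So the last object $\cE_\lambda$ satisfies $\cE_\lambda\in\cD_x$ and $\cE_\lambda^\vee\in\cD_{-x}$.

The $\cE_\lambda$ with $|\lambda-x|\le r$ generate $\cC^x_{\le r}$ as a thick subcategory. Since $\tX$ is projective over $G\tau$, finitely many of the line bundles $\O(\nu)$ generate $\QC(\tX)$. We take $\cE$ to be the sum of these $\cE_\lambda$, for $r$ large.

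Next, any $\cF\in\cD_x$ is connective for the standard t-structure. Indeed, choose a regular $x'$ such that $x-x'$ is dominant and $\nu-x'$ is dominant for all weights $\nu$ of $\cF$. Then $\cF\in\cD_{x'}$, and $\O(\nu)=\nabla^{x'}_\nu$ for these $\nu$. By Lemma~\ref{lem:weights}(3), $\wt_\nu\cF\simeq\Hom(\Delta^{x'}_\nu,\cF)$, which is connective. Hence so is $\cF$.

Thus $\cE$ and $\cE^\vee$ are both connective, and $\cE$ is a vector bundle. It has no higher self-extensions on $\tX$, by Corollary~\ref{cor:pairing}.
\end{proof}

\subsection{Partial resolutions}

\begin{atom}
Let $(P,N)$ be as in \S\ref{atm:cases}. The canonical bundle of $X_N$ is given by the character $\det\operatorname{Lie}P\otimes(\det\operatorname{Lie}N)^{-1}$, which is trivial in all three cases. Consider the proper maps of smooth stacks
\[
X\xleftarrow{\ i\ }(B\cap N)\tau/B\xrightarrow{\ \varpi\ }X_N.
\]
Put $\Pi:=\varpi_*i^*$. Its right adjoint is $\Pi^R=i_*\varpi^!$. As the canonical bundles of $X$ and $X_N$ are trivial, its left adjoint is $\Pi^R[\dim X_N]$. So $\Theta:=\Pi^R\Pi$ has left adjoint $\Theta[\dim X_N]$. In case (I), we have $\dim X_N=0$, $\Pi^R\simeq\varpi^*$ and $\Theta\simeq\Xi_P$.

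Set $z_0:=-\rho$ in case (II), and $z_0:=0$ otherwise. Call $z\in\Lambda_\R$ \emph{adapted} if $z-z_0$ is fixed by $W_P$.
\end{atom}

\begin{lemma}\label{lem:Theta}
If $z$ is adapted, then $\Theta\cD_z\subset\cD_z$.
\end{lemma}

\begin{proof}
We claim that $\Theta\O(\nu)\in\cC^z_{\le r}$ for $r=|\nu-z|$, and that its weight spaces on the sphere of radius $r$ are connective. Granting this, $\Theta$ and its left adjoint preserve $\cC^z_{<r}$. So $\Theta\nabla^z_\nu$ lies in $\cC^z_{\le r}\cap(\cC^z_{<r})^\perp$, and it has the same weight spaces on the sphere as $\Theta\O(\nu)$. Lemma~\ref{lem:nabla}(4) then gives the result.

In case (I), the claim is Lemma~\ref{lem:Xi}(1). In case (III), $N\tau$ is a fiber of $B\tau\to\operatorname{Spec}A$, so $\Theta=k\otimes_A-$ and the claim is clear.

In case (II), let $\rho_M$ be the half sum of the positive roots of $M$. Then
\[
\Theta\O(\nu)\simeq i_*\O\otimes\RG(P/B,\O(\nu))\otimes\O(-2\rho_M)[\dim P/B].
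\]
This is connective, so all of its weight spaces are. By the Koszul resolution, each weight of $i_*\O$ is a sum $\gamma$ of distinct positive roots of $M$. Hence $\gamma-\rho_M$ lies in the convex hull of $W_P\rho_M$.

By the strong linkage principle \cite[II.6.13]{Jan}, if a composition factor of $H^\bullet(P/B,\O(\nu))$ has highest weight $\mu$, then $\mu+\rho_M$ lies in the convex hull of $W_P(\nu+\rho_M)$. For a weight $\nu'$ of this factor, $\nu'+\gamma-\rho_M$ therefore lies in the same convex hull. So the weights of $\Theta\O(\nu)$ lie in the convex hull of $W_P(\nu+\rho_M)-\rho_M$. The claim follows, because $z+\rho_M$ is fixed by $W_P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Given an adapted $z$, put $x:=z-\epsilon\rho$ and take $\cE$ from Proposition~\ref{prop:tilting}. Define
\[
\cE^z_N:=\Pi\cE,\qquad\cE_N:=\cE^{z_0}_N.
\]
Then $\End_{\tX_N}(\cE^z_N)=\RG(\tX,\cE^\vee\otimes\Theta\cE)$ is connective, by Lemma~\ref{lem:Theta} and Corollary~\ref{cor:pairing}.

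The map $\varpi$ is surjective; in case (I), this is because every automorphism of $P$ preserves a Borel subgroup \cite[Thm.~7.2]{Ste}. Pullback along a surjection of Noetherian schemes is conservative, and so is $i_*$. Hence $\Pi^R$ is conservative on $\QC(\tX_N)$, and $\cE^z_N$ is a generator. If $P=B$, it is the restriction of a vector bundle, and so it is tilting.
\end{proof}

\subsection{Compatibility with Frobenius}

\begin{atom}\label{atm:circ}
Put $[q](t):=1+t+\dots+t^{q-1}$. Consider the $G$-invariant function $f(g):=\det\big([q](\Ad g)\mid\g\big)$ on $G\tau$. Its restriction to $B\tau$ lies in $A$. A superscript $\circ$ will denote the locus where $f$ is invertible.

The map $Z\to G\tau$ lands in this locus. Indeed, for $(g,h)\in Z$, the operator $\Ad g$ is conjugate to its $q$th power. So each eigenvalue $t$ satisfies $t^{q^m}=t$ for some $m\ge1$. If $[q](t)=0$, then $t^q=1$ and hence $t=1$. But $[q](1)=q\ne0$.

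We let $\sigma$ act on $\Lambda$ so that $\phi^*\O(\lambda)\simeq\O(\sigma\lambda)$.
\end{atom}

\begin{lemma}\label{lem:frob}
On $X^\circ$, we have $\phi^*\nabla^x_\mu\simeq\nabla^{\sigma x}_{\sigma\mu}$.
\end{lemma}

\begin{proof}
We first show that $\phi$ induces an isomorphism
\begin{equation}\label{eqn:bc}
k[B\tau]\otimes_{A,\phi}A[1/f]\xrightarrow{\ \sim\ }k[B\tau][1/f].
\end{equation}
The automorphisms $\tau$ and $\tau^q$ of $X^*(T)$ are conjugate under $\sigma$ and have finite order, so they generate the same group. Hence $\sigma$ preserves $(1-\tau)X^*(T)$. Each weight space of $k[T\tau]$ is freely generated over $A$ by a unit. So $k[T\tau]\otimes_{A,\phi}A\to k[T\tau]$ is an isomorphism.

It remains to see that $u\mapsto(ug)^qg^{-q}$ is an automorphism of the scheme $U$, for any point $g$ of $(T\tau)^\circ$ with values in a $k$-algebra. Filter $U$ by height. This is a central series, and on its graded pieces the map is the linear operator $[q](\Ad g)$, which is invertible. This proves \eqref{eqn:bc}.

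Taking $B$-cohomology, we get
\[
\Hom_{X^\circ}(\phi^*\cF,\phi^*\cG)\simeq\Hom_X(\cF,\cG)\otimes_{A,\phi}A[1/f]
\]
for $\cF,\cG\in\cC$. Therefore $\phi^*\nabla^x_\mu$ is right orthogonal, on $X^\circ$, to the thick subcategory generated by the $\O(\nu)$ with $|\nu-\sigma x|<|\mu-x|$. It receives a map from $\O(\sigma\mu)$ whose cone lies in that subcategory. The same is true of $\nabla^{\sigma x}_{\sigma\mu}$, and these two properties determine an object up to isomorphism.
\end{proof}

\begin{proposition}\label{prop:frob}
\begin{enumerate}
\item Let $\lambda$ be a character of $P$, and let $z$ be adapted with $\sigma z+\lambda-z$ dominant in $\Lambda_\R$. Then $\Hom_{\tX_N^\circ}(\cE^z_N,\phi^*\cE^z_N\otimes\O(\lambda))$ is connective.
\item $\Hom_{\tX_N^\circ}(\phi^*\cE_N,\cE_N)$ is connective.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x=z-\epsilon\rho$, and let $\cD^\circ_{\pm x}$ be the aisle in $\Perf(X^\circ)$ generated by the restrictions of the objects of $\cD_{\pm x}$. Inverting $f$ shows that Corollary~\ref{cor:pairing} holds on $\tX^\circ$ for these aisles. Also, $\Theta$ preserves $\cD_x^\circ$.

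In case (I), the functor $\Pi^R=\varpi^*$ commutes with $\phi^*$. In the other two cases, $\Pi$ commutes with $\phi^*$ by base change, because $\varpi$ is pulled back from $\rB B\to\rB P$. Both functors commute with twisting by $\lambda$.

(1) By Lemma~\ref{lem:frob} and Proposition~\ref{prop:mono}, the functor $\Psi:=\phi^*(-)\otimes\O(\lambda)$ carries $\cD_x$ into $\cD^\circ_{\sigma x+\lambda}\subset\cD^\circ_x$. The complex in question is $\RG(\tX^\circ,\cE^\vee\otimes\Psi\Theta\cE)$ in case (I), and $\RG(\tX^\circ,\cE^\vee\otimes\Theta\Psi\cE)$ otherwise. Both are connective.

(2) Here $z=z_0$, so $\sigma x=x$ and $\phi^*$ carries $\cD_{-x}$ into $\cD_{-x}^\circ$. In cases (II) and (III), the complex is $\RG(\tX^\circ,\phi^*\cE^\vee\otimes\Theta\cE)$, which is connective. In case (I), it is $\RG(\tX^\circ,\phi^*(\Theta\cE)^\vee\otimes\cE)$. Now $\Theta$ is its own left adjoint, so every $\Hom_X(\Theta\cE,\nabla^x_\nu)=\Hom_X(\cE,\Theta\nabla^x_\nu)$ is connective. Hence $(\Theta\cE)^\vee\in\cD_{-x}$, and we conclude as before.
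\end{proof}

\section{Bounding the universal trace functor}\label{sec:trace}

\subsection{The main result}

\begin{atom}
Cohomological degrees may be computed on the affine scheme $Z$, so we now forget equivariance where convenient. Let $m\colon\St_N\to\tX_N\times\tX_N$ be the natural closed immersion. The map $\delta$ of \S\ref{atm:trace} is the base change along $m$ of
\[
\kappa\colon\tX_N\times G\to\tX_N\times\tX_N,\qquad\kappa(y,h):=(y,h\phi(y)).
\]
This is a map of smooth varieties, so $\delta^*$ preserves coherence.
\end{atom}

\begin{lemma}\label{lem:conn}
Let $\cG$ be a $G$-equivariant compact generator of $\QC(\tX_N)$, and let $\lambda$ be a character of $P$. Suppose that the complexes
\[
\End_{\tX_N}(\cG),\qquad\Hom_{\tX_N^\circ}(\cG,\phi^*\cG\otimes\O(\lambda)),\qquad\Hom_{\St_N}(\cG^\vee\boxtimes\cG,\cF)
\]
are connective. Then $[\cF\otimes(\O(\lambda)\boxtimes\O)]$ is connective.
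\end{lemma}

\begin{proof}
The complex $\kappa^*m_*\cF$ is supported on $\tX_N^\circ\times G$, by \S\ref{atm:circ}. By base change,
\[
\RG\big(Z,[\cF\otimes(\O(\lambda)\boxtimes\O)]\big)\simeq\RG\big(\tX_N^\circ\times G,\O(\lambda)\otimes\kappa^*m_*\cF\big).
\]
The object $\cG^\vee\boxtimes\cG$ is a compact generator of $\QC(\tX_N\times\tX_N)$ with connective endomorphism algebra, and $m_*\cF$ corresponds to a connective module over that algebra. So $m_*\cF$ lies in the closure of $\cG^\vee\boxtimes\cG$ under colimits.

The right-hand side above commutes with colimits in $m_*\cF$. By equivariance of $\cG$, its value on $\cG^\vee\boxtimes\cG$ is $\Hom_{\tX_N^\circ}(\cG,\phi^*\cG\otimes\O(\lambda))\otimes k[G]$, which is connective.
\end{proof}

\begin{lemma}\label{lem:dual}
We have $\mathcal{H}om([\cF],\O_Z)\simeq[\sw^*\cF^\vee]$.
\end{lemma}

\begin{proof}
The source and target of $\kappa$ have trivial canonical bundles, so $\delta^!\simeq\delta^*[\dim G-d_N]$. Similarly, $Z$ is the preimage of the diagonal under a map $G\tau\times G\to G\tau\times G\tau$, so $\omega_Z\simeq\O_Z[\dim G]$. Since $\pi$ is proper,
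\[
\bD[\cF]\simeq\pi_*\delta^!\bD\cF\simeq[\bD\cF][\dim G-d_N]=[\sw^*\cF^\vee][\dim G].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Apply Lemma~\ref{lem:conn} with $\cG=\cE_N$ and $\lambda=0$. Its hypotheses on $\cG$ hold by Theorem~\ref{thm:A} and Proposition~\ref{prop:frob}(1). This gives the upper bound in (1).

Suppose that $(\cF^\vee)_\md$ is connective. This complex equals $\Hom(\cE_N\boxtimes\cE_N^\vee,\sw^*\cF^\vee)$. The generator $\cG=\cE_N^\vee$ also satisfies the hypotheses of Lemma~\ref{lem:conn}, by Proposition~\ref{prop:frob}(2). So $[\sw^*\cF^\vee]$ is connective. By Lemma~\ref{lem:dual} and biduality,
\[
[\cF]\simeq\mathcal{H}om([\sw^*\cF^\vee],\O_Z).
\]
This is coconnective by \eqref{eqn:dim}, which proves (2).

Under the hypotheses of (3), both $[\cF]$ and $\mathcal{H}om([\cF],\O_Z)$ therefore lie in degree $0$. On the Gorenstein scheme $Z$, this says that $[\cF]$ is maximal Cohen--Macaulay.

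Finally, duality for the proper map $\St_N\to G\tau$ gives $(\cF^\vee)_\md\simeq\bD_{G\tau}(\cF_\md)[-d_N]$. The functor $\bD_{G\tau}$ takes coherent complexes in degrees $\ge a$ to complexes in degrees $\le-a$. So $(\cF^\vee)_\md$ lies in degrees $\le d_N-a$. Applying (2) to a shift of $\cF$ gives the lower bound in (1).
\end{proof}

\begin{remark}
The proof uses only that $\cE_N$ is an equivariant generator for which $\End(\cE_N)$ and the two $\Hom$-spaces between $\cE_N$ and $\phi^*\cE_N$ are connective. For split groups in characteristic $0$, the exponential identifies case (II) with the setting of \cite{Pro}, and $\phi$ with scaling by $q$. The tilting bundles used there are equivariant for scaling, so they have these properties. Thus the proof also recovers the specialization of Propp's theorem at $q$, without the assumption in \cite[\S7.1]{Pro} that $\cF$ has a graded lift.
\end{remark}

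\subsection{Twisted coherent Springer sheaves}

\begin{proposition}\label{prop:tame}
In the setting of \S\ref{atm:general}, let $\bar\lambda\in\Lambda_\R$ be the $\sigma$-average of the image of $\lambda\in X^*(P)$. If $\bar\lambda$ is dominant, then $\cS_N(\lambda)$ is connective. Assuming \eqref{eqn:dim}, it is coconnective if $\bar\lambda$ is antidominant, and it is a maximal Cohen--Macaulay sheaf if $\bar\lambda$ is both.
\end{proposition}

\begin{proof}
Let $\cF$ be the structure sheaf of the diagonal in $\St_N$. By base change, $\cS_N(\lambda)=[\cF\otimes(\O(\lambda)\boxtimes\O)]$.

The automorphism $\sigma$ has finite order on $\Lambda_\R^{W_P}$. So we can write $\lambda-\bar\lambda=(1-\sigma)z_1$ with $z_1\in\Lambda_\R^{W_P}$. Then $z:=z_0+z_1$ is adapted, and $\sigma z+\lambda-z=\bar\lambda$. Take $\cG:=\cE^z_N$. The first and third complexes in Lemma~\ref{lem:conn} both equal $\End(\cG)$, which is connective. The second is connective when $\bar\lambda$ is dominant, by Proposition~\ref{prop:frob}(1). This proves the first claim.

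Lemma~\ref{lem:dual} gives $\mathcal{H}om(\cS_N(\lambda),\O_Z)\simeq\cS_N(-\lambda)$. The other two claims follow as in the proof of Theorem~\ref{thm:B}.
\end{proof}

\begin{proposition}\label{prop:wild}
For arbitrary quasi-split $\check G$, the same three conclusions hold for $\Eis_P(\lambda)$ over $k$.
\end{proposition}

\begin{proof}
The stack $\Par_G$ is a union of open and closed substacks of the form $(\rB G)^{hW'}$. Here the superscript denotes homotopy fixed points, and $W'$ is a discretized quotient of the Weil group. It is an extension
\[
1\to Q\to W'\to\Gamma_q\to1
\]
with $Q$ a finite $p$-group. Over such a substack, $\Par_P$ is $(\cP/G)^{hW'}$, where $\cP$ is the variety of parabolics conjugate to $P$.

The claims are \'etale local on $\Par_G$, so fix a $k$-point. After twisting the action of $W'$ by the corresponding cocycle, we may assume that it is the trivial cocycle. Let $C$ be the identity component of $G^Q$. Since $|Q|$ is invertible in $k$, this is a smooth reductive group \cite[Thm.~2.1]{PY} with Lie algebra $\g^Q$. The group $\Gamma_q$ acts on $C$ through the normalizer of $C$ in a linear algebraic group. So its image in $\operatorname{Out}(C)$ is finite.

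The map $\rB C\to(\rB G)^{hQ}$ is $\Gamma_q$-equivariant. It is \'etale, because $\RG(Q,\g)=\g^Q$. Hence
\[
(\rB C)^{h\Gamma_q}\to(\rB G)^{hW'}
\]
is an \'etale neighborhood of our point. Its source is the stack of tame parameters for $C$, which thus satisfies \eqref{eqn:dim}.

The pullback of $\Par_P$ to this neighborhood is $(\cP^Q/C)^{h\Gamma_q}$. Indeed, the derived fixed locus of $Q$ on $\cP$ is the smooth projective variety $\cP^Q$. Taking $Q$-invariants is exact, so $\g^Q$ surjects onto each tangent space of $\cP^Q$. The components of $\cP^Q$ are therefore single $C$-orbits, of the form $C/P_j$ with $P_j$ parabolic.

Only the $\Gamma_q$-stable components contribute to the fixed points. Since $P_j$ is its own normalizer, $\Gamma_q$ acts on such a component through its action on parabolic subgroups of $C$. So the pullback of $\Eis_P(\lambda)$ is a finite direct sum of complexes $\cS_{P_j}(\lambda_j)$ for the group $C$, all in case (I). Here $\O(\lambda_j)$ is the restriction of $\O(\lambda)$ to $C/P_j$.

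A character of a parabolic is dominant if and only if its line bundle on the flag variety is nef. The restriction map $\operatorname{Pic}(\cP)\to\operatorname{Pic}(C/P_j)$ is $W'$-equivariant and preserves nefness. So $\bar\lambda_j$ is dominant (resp.\ antidominant) whenever $\bar\lambda$ is. We conclude by Proposition~\ref{prop:tame}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
On each quasi-compact open substack, $\cS$ is a bounded coherent complex. Its formation commutes with derived base change from $\Z[1/p]$ to $k$, and Propositions~\ref{prop:tame} and~\ref{prop:wild} describe these fibers.

Suppose that all fibers are connective. If the top cohomology sheaf of $\cS$ lay in positive degree, it would vanish on every fiber, contradicting Nakayama's lemma. So $\cS$ is connective.

Suppose that all fibers are coconnective. For a prime $\ell\ne p$, the $\ell$-torsion of $H^i(\cS)$ is a quotient of $H^{i-1}(\cS\otimes\mathbb{F}_\ell)$. So $H^i(\cS)$ is torsion-free for $i\le0$. For $i<0$, it also vanishes after tensoring with $\mathbb{Q}$, and so it is zero. This proves (1).

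In case (2), both arguments apply. So $\cS$ is a sheaf in degree $0$ with no $\Z$-torsion, hence flat over $\Z[1/p]$. Its fibers are maximal Cohen--Macaulay by the same two propositions.
\end{proof}

\end{document}
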